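\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\dsp}{\displaystyle}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jap}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{The Vlasov-Poisson limit for 3-D point charges with a noise of nearly collisional size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Vlasov-Poisson system, on arbitrary time intervals, from $N$ point charges which repel each other by the exact Coulomb force and undergo a velocity diffusion as small as $(\log N)^{12}/N$. For smooth data with two-sided Gaussian bounds, chaos propagates in total variation at the rate $N^{-1/2}$, up to logarithms. So weak a noise had been reached only for forces less singular than Coulomb's \cite{NN}.
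\end{abstract}

\section{Introduction}

This paper is concerned with the motion of a large number $N$ of identical point charges in $\R^3$. They repel each other by the Coulomb force, without any cutoff, and their velocities are slightly perturbed by independent Brownian motions $B_i$. In the mean-field scaling the equations are
\begin{equation}
\label{eq:system}
\begin{cases}
\dsp dX_i=V_i\,dt,\qquad i=1,\ldots,N\\[0.4em]
\dsp dV_i=\frac1N\sum_{j\neq i}\frac{X_i-X_j}{|X_i-X_j|^3}\,dt+\sqrt{2\nu}\,dB_i .
\end{cases}
\end{equation}
At time zero the particles are independent, with common density $f_0$. When $N\to\infty$ and $\nu\to0$ they are expected to remain almost independent, with a density $f$ solving the Vlasov-Poisson system
\begin{equation}
\label{eq:VP}
\begin{cases}
\dsp \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f(0)=f_0\\[0.4em]
\dsp E=\frac{x}{|x|^3}\ast\rho,\qquad \rho=\int_{\R^3}f\,dv .
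\end{cases}
\end{equation}

\medskip

What is known about this limit depends on the singularity of the force and on the size of the noise.

For $\nu=0$, Lipschitz forces were treated in \cite{BH}, \cite{Do}, mildly singular ones in \cite{HJ}, bounded ones in \cite{JW} and locally square integrable ones in \cite{BDJ}. Duerinckx and Jabin \cite{DJ} have recently reached the Coulomb force in dimension two. In dimension three the available results need either monokinetic data \cite{Se} or a cutoff, whose radius has been lowered to $N^{-1/3+}$ in \cite{LzP} and to $N^{-5/12+}$ in \cite{FP}.

For fixed $\nu>0$ the limit equation contains a Fokker-Planck term. It was derived without cutoff, for short times, in \cite{BJS} in dimension two and in \cite{FW} in dimension three; see also \cite{JiW} for related quantitative results.

To obtain \eqref{eq:VP} itself the noise has to vanish. The closest work to ours is that of Nam and Nguyen \cite{NN}, who take $\nu=N^{-a}$ with $1/2<a<1$. In dimension three they prove weak convergence of the marginals, without a rate, for all odd forces bounded by $C|x|^{-s}$ with $1\leq s<2$. They leave the Coulomb case $s=2$ as an open problem.

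\medskip

Two new phenomena appear at $s=2$. The correlations created by binary encounters have a logarithmically divergent $L^2$ norm, so that no bound uniform in $N$ can be expected for them. Moreover some pairs come within distance $1/N$ and are deflected by an angle of order one, so that the force between two given particles is no longer a perturbation.

Here we treat the repulsive Coulomb case in the range
\begin{equation}
\label{eq:nu}
\frac{(\log N)^{12}}{N}\leq\nu\leq\frac1{\sqrt N},
\end{equation}
which contains that of \cite{NN}. The data are smooth and satisfy Gaussian bounds from above and from below, with no smallness condition. We show that on any interval $[0,T]$ the law $F_{N,k}$ of $k$ particles obeys
\begin{equation*}
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1}\leq C\sqrt{\frac{k(\log N)^5}{N}},\qquad 1\leq k\leq N.
\end{equation*}
According to Landau's formal theory, the collisions produce by themselves a velocity diffusion of order $(\log N)/N$. Thus the noise we add exceeds the one already present in the deterministic system only by a power of $\log N$. We do not settle the case $\nu=0$.

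\medskip

Our starting point is the work of Marchioro, Miot and Pulvirenti \cite{MMP} on a plasma interacting with finitely many point charges. Following \cite{CM}, they control each trajectory by an energy whose time derivative does not contain the singular force. They then bound the time integral of that force by differentiating twice the distance to the charge, the repulsion having a favourable sign (Lemma 1 of \cite{MMP}). We apply the same two devices to groups of correlated particles, and turn them into a weight for an $L^2$ estimate of the correlations. The main new point is that the virial functional is localized and divided by the local number of particles. This keeps it linear in the size of the group and makes the logarithmic divergence harmless.

\medskip

Several other ingredients are borrowed. The use of a virial (or Morawetz) multiplier in a hierarchy of correlations, and the absorption of the terms of order $N^{-1/2}$ by a noise $\nu\gg1/N$, are due to \cite{NN}, where they are applied to the dual hierarchy of \cite{BDJ}. Multipliers summed over pairs are familiar from the interaction Morawetz estimates \cite{CKSTT}. Time-dependent energy weights go back to \cite{La} and were used for singular mean-field limits in \cite{BJS}, and a Gibbs factor in the reference law appears in \cite{FW}. Finally, the expansion around a Poisson state is the classical counterpart of the coherent state method for bosons \cite{RS}.

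\medskip

The paper is arranged as follows. Section \ref{sec:prelim} contains the hypotheses and an outline of the argument. In Section \ref{sec:main} we compare the law of the $N$ charges with $f^{\otimes N}$ (Theorem \ref{thm:main}). Propagation of chaos (Theorem \ref{thm:chaos}) is deduced in Section \ref{sec:chaos}, and Section \ref{sec:final} discusses the limits of the method.

\section{Preliminaries and outline of the argument}
\label{sec:prelim}

We write $z=(x,v)\in\R^3\times\R^3$, $\jap v=(1+|v|^2)^{1/2}$, $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$.

Let $\omega:\R^3\to[0,\infty)$ be a Lipschitz function such that $e^{-\omega}$ is integrable, for instance $|x|$ or $4\log(1+|x|)$. We assume that $f_0$ is a smooth probability density satisfying, for all multi-indices $\gamma$,
\begin{equation}
\label{eq:data}
f_0\geq c\,e^{-\omega(x)-b_1|v|^2},\qquad
|\partial^\gamma f_0|\leq C_\gamma e^{-\omega(x)-b_2|v|^2},\qquad 0<b_2\leq b_1<2b_2 .
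\end{equation}
Any nonnegative function in $C_c^\infty$ enters this class, up to normalization, after adding an arbitrarily small multiple of $e^{-\jap x-|v|^2}$.

The time $T>0$ is fixed and arbitrary. The letters $C,c,C_i,c_i$ denote positive constants depending only on $T$ and on the quantities in \eqref{eq:data}. We always assume \eqref{eq:nu}, and we take $N$ larger than a constant of the same kind.

\begin{prop}
\label{prop:VP}
System \eqref{eq:VP} has a unique global solution with $\rho$ bounded on bounded time intervals. It is smooth, and it satisfies the bounds in \eqref{eq:data} uniformly on $[0,T]$, with $b_1$ replaced by any larger number and $b_2$ by any smaller one.
\end{prop}

\begin{proof}
By \cite{LP}, a nonnegative datum in $L^1\cap L^\infty$ with finite velocity moments of all orders generates a global solution whose field is bounded on $[0,T]\times\R^3$. Under the pointwise bound in \eqref{eq:data} the density $\rho$ is bounded as well, and such solutions are unique \cite{Lo}.

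If $(x_0,v_0)$ is the origin of the characteristic which reaches $(x,v)$ at time $t$, then $|v_0-v|\leq C$ and $|x_0-x|\leq C\jap v$. Hence $\omega(x_0)-\omega(x)$ and $|v_0|^2-|v|^2$ are $\mathcal O(\jap v)$, which gives the two bounds for $f$. Since $\rho\in L^1\cap L^\infty$, the field is log-Lipschitz, so the flow and $\rho$ are H\"older continuous, uniformly in space. By Schauder's estimates $E$ has one derivative more than $\rho$, while the flow, and therefore $\rho$, is as regular as $E$. By induction all derivatives of the flow are bounded, and the bounds on $\partial^\gamma f$ follow from the chain rule.
\end{proof}

We fix $b>b_1$ and $\delta\in(0,1)$ with $b+4\delta<2b_2$. Then on $[0,T]$, for some $C_0\geq1$,
\begin{equation}
\label{eq:fbounds}
\frac1f\leq W_0:=C_0e^{\omega(x)+b|v|^2},\qquad
\sum_{|\gamma|\leq2}|\partial^\gamma f|\leq Ce^{-\omega(x)-(b/2+2\delta)|v|^2}.
\end{equation}
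We also set
\begin{equation}
\label{eq:param}
\begin{gathered}
\beta(t)=b+3\delta-\frac{\delta t}{T},\qquad L=\log N,\\
\eps=N^{-3},\qquad \ell=N^{-3/4},\qquad R=L^{-3},\qquad M=L^6 .
\end{gathered}
\end{equation}

Extremely close encounters are excluded by the total energy.

\begin{prop}
\label{prop:nocoll}
Let $\tau_r$ be the first time at which two of the particles \eqref{eq:system} are at distance at most $r$. Then $\mathbb P(\tau_r\leq T)\leq CN^2r$. In particular \eqref{eq:system} has almost surely a unique global solution.
\end{prop}

\begin{proof}
Let $H=\frac12\sum_i|V_i|^2+\frac1N\sum_{i<j}|X_i-X_j|^{-1}$. By It\^o's formula
$\mathbb E H(T\wedge\tau_r)\leq\mathbb EH(0)+3\nu NT\leq CN$. On the event $\tau_r\leq T$ we have $H(\tau_r)\geq1/(Nr)$.
\end{proof}

Let $\chi$ be a smooth nonincreasing function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We define
\begin{equation*}
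\phi(x)=\int_{|x|}^\infty\frac{1-\chi(r/\eps)}{r^2}\,dr,\qquad K=-\nabla\phi,\qquad u(x)=\phi(x)\chi(|x|/\ell).
\end{equation*}
The force $K(x)$ is a nonnegative multiple of $x$. It vanishes for $|x|\leq\eps/2$ and is the Coulomb force for $|x|\geq\eps$. By Proposition \ref{prop:nocoll}, using $K$ in \eqref{eq:system} changes the law of the particles by at most $C/N$ in $L^1$. We shall therefore work with $K$. Note that
\begin{equation}
\label{eq:u}
\begin{gathered}
|K|\leq|x|^{-2},\qquad 0\leq u\leq|x|^{-1}\mathbf 1_{|x|\leq\ell},\qquad|\nabla u|\leq C|K|,\\
K+\nabla u=0\quad\text{for }|x|\leq\ell/2 .
\end{gathered}
\end{equation}

\medskip

It is convenient to let the number of particles vary while the coupling constant remains $1/N$. A configuration $Z=(z_1,\ldots,z_n)$ may thus have any number $n=n(Z)\geq0$ of points. A function $F(Z)$ is a sequence $(F_n)$ of symmetric functions, and integration over a capital letter means
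\begin{equation*}
\int F(Z)\,dZ=\sum_{n\geq0}\frac1{n!}\int_{\R^{6n}}F_n\,dz_1\ldots dz_n .
\end{equation*}
We write $Z^i$ and $Z^{ij}$ for $Z$ deprived of $z_i$, or of $z_i$ and $z_j$, and $(Y,z)$ for $Y$ with the point $z$ added. We shall constantly use the identity
\begin{equation}
\label{eq:mecke}
\int\sum_iF(Z^i;z_i)\,dZ=\iint F(Y;z)\,dz\,dY
\end{equation}
and its analogue for sums over ordered pairs $i\neq j$. The gradient in all the velocities is denoted by $\nabla_V$, and
\begin{equation*}
h(Z)=\sum_i\big(1+|v_i|^2\big),\qquad U(Z)=\frac1N\sum_{i<j}u(x_{ij}).
\end{equation*}

Densities evolve by the semigroup $P_t$ generated by
\begin{equation*}
\cL=\sum_i\Lambda_i-\frac1N\sum_{i<j}K(x_{ij})\cdot(\nabla_{v_i}-\nabla_{v_j}),\qquad
\Lambda=-v\cdot\nabla_x+\nu\Delta_v .
\end{equation*}
It acts separately on each component and preserves positivity and mass. Our reference densities are
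\begin{equation}
\label{eq:ref}
\Pi_t(Z)=e^{-N}\prod_iNf(t,z_i),\qquad G_t=e^{-\beta(t)U}\,\Pi_t .
\end{equation}
The first is the Poisson state of intensity $Nf(t)$, so that $\int\Pi_t\,dZ=1$.

\medskip

Let us describe the argument informally. We start from $G_{t_0}$ and expand the evolved density around $G_t$. The coefficients $g_n$ of the expansion describe groups of $n$ correlated particles. Each $g_n$ follows the $n$-body dynamics in the mean field, and is coupled to $g_{n\pm1}$ and $g_{n\pm2}$. We estimate $g$ in $L^2$ with the weight $\exp(\beta\sum|v_i|^2)$. Together with the factor $e^{-\beta U}$ in \eqref{eq:ref}, this amounts to weighting by the \emph{energy of the group}, so that the singular part of the internal force drops out.

The coupling terms contain the kernel $|x|^{-2}$, which is not square integrable. What compensates for this is that \emph{encounters are short}. For two charges alone, the distance $r=|x_{12}|$ satisfies
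\begin{equation*}
\ddot r=\frac{|v_{12}|^2-\dot r^2}{r}+\frac2{Nr^2},
\end{equation*}
as in \cite{MMP}. Inserting a multiple of $-\dot r$ in the exponent of the weight thus produces a damping of order $1/r$. Against it the kernel costs only $\int_{1/N}^1dr/r=L$.

If $\dot r$ is summed over all pairs, the result has size $n^2$, whereas the exponent of the weight must stay linear in $n$. For $n\leq M$ we would have to divide by $M$. The norm could then grow like $e^{CML}$, and this would destroy the gain $e^{-cM}$ obtained by truncating the hierarchy at $n=M$. We divide instead by the number of particles of the group lying within distance about $R$ of the pair. A newly created pair is spread over a macroscopic region and seldom falls near the others, so this number is typically of order one. The growth is then only $e^{CL^5}$.

This controls one time step $\Delta T$, independent of $N$. The errors are so small that the step can be repeated up to time $T$.

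\section{The law of the charges}
\label{sec:main}

Let $F_N(t)$ be the probability density of the solution of \eqref{eq:system} with initial law $f_0^{\otimes N}$. Our main estimate is

\begin{thm}
\label{thm:main}
Let $f_0$ satisfy \eqref{eq:data}, let $f$ be the solution of \eqref{eq:VP} and let $T>0$. There exist $C$ and $N_0$ such that for all $N\geq N_0$, all $\nu$ in the range \eqref{eq:nu} and all $t\in[0,T]$
\begin{equation*}
\int_{\R^{6N}}\Big(F_N(t)-e^{C(\log N)^5}f(t)^{\otimes N}\Big)_+\,dz_1\ldots dz_N\leq\frac C{\sqrt N}.
\end{equation*}
\end{thm}

It rests on the following estimate for a single time step.

\begin{prop}
\label{prop:step}
There exist constants $\Delta T>0$ and $C_1$ such that, for $0\leq t_0\leq t\leq\min(t_0+\Delta T,T)$ and all $a\geq0$,
\begin{equation*}
\int\big(P_{t-t_0}G_{t_0}-e^aG_t\big)_+\,dZ\leq e^{C_1L^5-a}+e^{-\delta M/10}.
\end{equation*}
\end{prop}

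Let us first check that Proposition \ref{prop:step} implies Theorem \ref{thm:main}. Set $a_0=0$ and $a_{k+1}=2a_k+(C_1+1)L^5$. For $k\leq T/\Delta T+1$ we have $a_k\leq CL^5$, hence $a_k-\delta M/10\leq-L^5$. We claim that for these $k$
\begin{equation}
\label{eq:iter}
\int\big(P_tG_0-e^{a_k}G_t\big)_+\,dZ\leq2ke^{-L^5},\qquad 0\leq t\leq\min(k\Delta T,T).
\end{equation}
This is clear for $k=0$. Given $t\leq\min((k+1)\Delta T,T)$, let $t_0=\max(t-\Delta T,0)$ and $a=a_{k+1}-a_k$. Then
\begin{equation*}
\big(P_tG_0-e^{a_{k+1}}G_t\big)_+\leq P_{t-t_0}\big(P_{t_0}G_0-e^{a_k}G_{t_0}\big)_+
+e^{a_k}\big(P_{t-t_0}G_{t_0}-e^aG_t\big)_+ .
\end{equation*}
By Proposition \ref{prop:step} the integral of the last term is at most $2e^{-L^5}$, and \eqref{eq:iter} follows by induction.

We keep in \eqref{eq:iter} only the component $n=N$. Since $e^{-N}N^N/N!\geq1/(3\sqrt N)$ and $U\geq0$, we obtain
\begin{equation*}
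\int_{\R^{6N}}\Big(P_t\big(e^{-\beta(0)U}f_0^{\otimes N}\big)-e^{CL^5}f(t)^{\otimes N}\Big)_+\leq C\sqrt Ne^{-L^5}.
\end{equation*}
On the other hand
\begin{equation*}
\int_{\R^{6N}}\big(1-e^{-\beta(0)U}\big)f_0^{\otimes N}\leq CN\|u\|_{L^1}\leq CN\ell^2=\frac C{\sqrt N},
\end{equation*}
and $\|F_N(t)-P_tf_0^{\otimes N}\|_{L^1}\leq C/N$ by Proposition \ref{prop:nocoll}. Theorem \ref{thm:main} follows.

\medskip

The rest of the section contains the proof of Proposition \ref{prop:step}.

\subsection{The equations for the correlations}

Conjugating by the Gibbs factor we find
\begin{equation}
\label{eq:conj}
(\partial_t-\cL)\big(e^{-\beta U}F\big)=e^{-\beta U}(\partial_t-\widetilde\cL)F,\qquad
\widetilde\cL=\sum_i\Lambda_i+\frac1N\sum_{i<j}\Gamma_{ij}.
\end{equation}
Here $\Gamma_{ij}$ is the following operator, acting on the variables $(z,z')=(z_i,z_j)$:
\begin{equation*}
\begin{gathered}
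\Gamma=-K(x-x')\cdot(\nabla_v-\nabla_{v'})+J(z,z'),\\
J(z,z')=\beta\,\nabla u(x-x')\cdot(v-v')+\dot\beta\,u(x-x').
\end{gathered}
\end{equation*}
It is invariant under the exchange of $z$ and $z'$.

To a function $F$ we associate the generating functional
\begin{equation*}
\widehat F(\psi)=\int F(Z)\prod_i\psi(z_i)\,dZ,\qquad\psi\in L^\infty(\R^6).
\end{equation*}
If $g$ is integrable and has finitely many nonzero components, we define $\cS_tg$ by
\begin{equation}
\label{eq:S}
\widehat{\cS_tg}(\psi)=\exp\Big(\sqrt N\int f(t)\varphi\,dz\Big)\,\widehat g(\varphi),\qquad\varphi=\sqrt N(\psi-1).
\end{equation}
Expanding in powers of $\psi$, one sees that each component of $\cS_tg$ is a finite combination of tensor products of copies of $f(t)$ with marginals of the $g_n$. For $g=(1,0,0,\ldots)$ we have $\cS_tg=\Pi_t$.

To write the equation satisfied by $g$ we set $E_\eps=K\ast\rho$ and
\begin{equation*}
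\begin{gathered}
\bar J(z)=\int J(z,z')f(z')\,dz',\qquad
B(z,z')=-K(x-x')\cdot\nabla_vf(z)+J(z,z')f(z),\\
S=\sqrt N\big(\nu\Delta_vf+(E-E_\eps)\cdot\nabla_vf+\bar Jf\big).
\end{gathered}
\end{equation*}
The evolution of a group of particles in the mean field is governed by
\begin{equation*}
\begin{gathered}
\cA=-\cT+\nu\sum_i\Delta_{v_i}+\frac1N\sum_{i<j}J(z_i,z_j),\\
\cT=\sum_iv_i\cdot\nabla_{x_i}+\sum_i\Big(E_\eps(x_i)+\frac1N\sum_{j\neq i}K(x_{ij})\Big)\cdot\nabla_{v_i}.
\end{gathered}
\end{equation*}
The coupling is $\cB=\cB_1+\cB_2+\cB_3$, where
\begin{equation*}
\begin{split}
\cB_1g(Z)&=\sum_{i<j}\Gamma(f\otimes f)(z_i,z_j)\,g(Z^{ij})+\frac12\iint J(z,z')\,g(Z,z,z')\,dz\,dz',\\
\cB_2g(Z)&=\frac1{\sqrt N}\sum_{i\neq j}\Gamma_{ij}\big[f(z_j)g(Z^j)\big]
+\frac1{\sqrt N}\sum_i\int\Gamma_{i*}\,g(Z,z_*)\,dz_*,\\
\cB_3g(Z)&=\sum_i\int B(z_i,z)\,g(Z^i,z)\,dz+\sum_iS(z_i)g(Z^i)\\
&\quad+\sqrt N\int\bar J(z)g(Z,z)\,dz+\Big(\sum_i\bar J(z_i)+\frac N2\int\bar Jf\,dz\Big)g(Z).
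\end{split}
\end{equation*}

\begin{lemma}
\label{lemma:alg}
Let $g$ have finitely many nonzero components, with $\int g^2\prod_if(t,z_i)^{-1}dZ<\infty$. Then
\begin{equation}
\label{eq:iso}
\Big(\int|\cS_tg|\,dZ\Big)^2\leq\int\frac{(\cS_tg)^2}{\Pi_t}\,dZ=\int\frac{g^2}{\prod_if(t,z_i)}\,dZ .
\end{equation}
If $g$ depends on time, and $(1+h)g$ and $\nabla_Vg$ are integrable in $(t,Z)$, then in the sense of distributions
\begin{equation}
\label{eq:inter}
(\partial_t-\widetilde\cL)\cS_tg=\cS_t(\partial_t-\cA-\cB)g .
\end{equation}
\end{lemma}

\begin{proof}
The inequality in \eqref{eq:iso} is Cauchy-Schwarz. The equality is the Wiener-It\^o isometry for the Poisson process \cite{LaP}, whose proof we recall. For bounded $p$, formula \eqref{eq:S} also makes sense for $g^p(Z)=\prod_i(fp)(z_i)$, and gives
\begin{equation*}
\cS_tg^p=\Pi_t\,e^{-\sqrt N\int fp}\prod_i\big(1+N^{-1/2}p(z_i)\big).
\end{equation*}
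Both $\int\cS_tg^p\,\cS_tg^{p'}\,\Pi_t^{-1}dZ$ and $\int g^pg^{p'}\prod_if(z_i)^{-1}dZ$ are equal to $\exp\int fpp'$. Comparing the homogeneous terms in $p$ and $p'$ proves the equality on the span of the tensor powers $(fp)^{\otimes n}$, which is dense.

Next, let $\partial_z$ denote the functional derivative, so that $\partial_z\widehat F$ is the generating functional of $F(\cdot,z)$. For $\psi\in C_c^\infty$, by \eqref{eq:mecke},
\begin{equation*}
\widehat{\widetilde\cL F}(\psi)=\int\psi(z)\Lambda\partial_z\widehat F\,dz
+\frac1{2N}\iint\psi(z)\psi(z')\,\Gamma\partial_z\partial_{z'}\widehat F\,dz\,dz'.
\end{equation*}
When $F=\cS_tg$ we substitute $\psi=N^{-1/2}(\varphi+\sqrt N)$. After factoring out the exponential in \eqref{eq:S}, the derivative in $\psi$ becomes $\sqrt N\,\mathrm d_z$ acting on $\widehat g(\varphi)$, where $\mathrm d_z=\partial_z+\sqrt Nf(z)$. Since $\Lambda$ is in divergence form, \eqref{eq:inter} holds provided $(\cA+\cB)g$ has the generating functional
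\begin{equation*}
\begin{split}
&\int\varphi(z)\Big(\Lambda\partial_z\widehat g+\sqrt N(\Lambda f-\partial_tf)\,\widehat g\Big)dz\\
&\qquad+\frac1{2N}\iint\big(\varphi(z)+\sqrt N\big)\big(\varphi(z')+\sqrt N\big)\,\Gamma\,\mathrm d_z\mathrm d_{z'}\widehat g\,dz\,dz'.
\end{split}
\end{equation*}
We expand the second line, using
\begin{equation*}
\int\Gamma\Theta\,dz'=\int\big(-K(x-x')\cdot\nabla_v\Theta+J\Theta\big)dz',\qquad
\iint\Gamma\Theta\,dz\,dz'=\iint J\Theta\,dz\,dz'.
\end{equation*}
The terms with two factors $\varphi$ give $\frac1N\sum_{i<j}\Gamma_{ij}g$ and the first terms of $\cB_1$ and $\cB_2$. Those with one factor $\varphi$ give the second term of $\cB_2$, the term containing $B$, the term $\sum_i(-E_\eps(x_i)\cdot\nabla_{v_i}+\bar J(z_i))g$, and
\begin{equation*}
\sqrt N\sum_i\big(-E_\eps\cdot\nabla_vf+\bar Jf\big)(z_i)\,g(Z^i).
\end{equation*}
As $\Lambda f-\partial_tf=\nu\Delta_vf+E\cdot\nabla_vf$ by \eqref{eq:VP}, this last expression combines with the first line into $\sum_iS(z_i)g(Z^i)$. The terms without $\varphi$ give the second term of $\cB_1$ and the two integrals of $\bar J$ in $\cB_3$. This is the required expression. Finally, the functions $\psi^{\otimes n}$ span a dense subspace of the symmetric test functions.
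\end{proof}

We record some bounds on the coefficients. Let $k=|K|+u$, so that $k(x)\leq C\min(|x|^{-2},N^6)$. Then
\begin{equation}
\label{eq:coeff}
\begin{gathered}
|J(z,z')|\leq Ck(x-x')\jap v\jap{v'},\qquad|\bar J|\leq C\ell^2\jap v,\\
|S|\leq C\jap v\sum_{|\gamma|\leq2}|\partial^\gamma f| .
\end{gathered}
\end{equation}
The first follows from \eqref{eq:u}. For the second we move the derivative from $u$ to $f$ and use $\|u\|_{L^1}\leq C\ell^2$. For the third we use $\nu\leq N^{-1/2}$ and $|E-E_\eps|\leq C\eps$.

We shall also need a crude bound on $\cB$ in the norms
\begin{equation*}
\|g\|_\sigma^2=\int g^2\,e^{\sigma h}\prod_iW_0(z_i)\,dZ,\qquad0\leq\sigma\leq\delta .
\end{equation*}
If $g_n=0$ for $n>M$, then
\begin{equation}
\label{eq:crude}
\|\cB g\|_\sigma\leq N^7\big(\|\nabla_Vg\|_\sigma+\|(1+h)g\|_\sigma\big).
\end{equation}
Indeed, we bound $k$ by $CN^6$. Each variable added by $\cB$ carries $\jap v$ times $f$ or one of its derivatives, which by \eqref{eq:fbounds} is square integrable against $W_0e^{\sigma|v|^2}$. Each integrated variable is handled by Cauchy-Schwarz, since $\jap v^2/W_0$ is integrable. The sums and the factorials contribute a fixed power of $M$.

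\medskip

From now on $t_0$ is fixed and $t$ varies in $[t_0,t_1]$, where $t_1=\min(t_0+\Delta T,T)$. We set $\chi_M=\chi(h/M)$ and define $g$ by the truncated hierarchy
\begin{equation}
\label{eq:trunc}
\partial_tg=\cA g+\chi_M\cB(\chi_Mg),\qquad g(t_0)=(1,0,0,\ldots).
\end{equation}
Since $h\geq n$, we have $g_n=0$ for $n>M$. Thus \eqref{eq:trunc} is a finite system of linear Kolmogorov equations with smooth coefficients and bounded forces, and the coupling is of first order and compactly supported in the velocities.

For fixed $N$, it is solved by Picard iteration in the $L^2$ space with weight $\prod_ie^{\omega(x_i)+(\beta(t)+1)|v_i|^2}$. The operator $\cA$ satisfies the usual energy inequality in this space because $\dot\beta<0$ and $\nu$ is small, and the coupling is controlled by \eqref{eq:crude}. The solution is continuous in time, and $\nabla_Vg$ is square integrable in time, with values in this space. This justifies, by mollification, the integrations by parts performed below.

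The heart of the proof is

\begin{prop}
\label{prop:energy}
If $\Delta T$ is a sufficiently small constant, the solution of \eqref{eq:trunc} satisfies
\begin{equation*}
\sup_{t_0\leq t\leq t_1}\|g(t)\|_\delta^2+\nu\int_{t_0}^{t_1}\|\nabla_Vg(t)\|_\delta^2\,dt\leq e^{C_1L^5}.
\end{equation*}
\end{prop}

Until $\Delta T$ is chosen, at the end of Paragraph \ref{sub:coupling}, no constant depends on it.

\subsection{Virial and energy estimates}

We introduce the odd Lipschitz vector field
\begin{equation*}
\xi(x)=\alpha(|x|)\frac x{|x|},\qquad
\alpha(r)=\min\Big(1,\frac{2r}\eps\Big)\Big(2-(1+Nr)^{-1/L}\Big).
\end{equation*}
We have $0\leq\alpha\leq2$, and $\alpha\geq1$ on the support of $K$. The matrix $\nabla\xi$ is symmetric, with eigenvalues $\alpha'(r)$ and $\alpha(r)/r$. Since $(1+N)^{-1/L}\geq e^{-2}$, we get
\begin{equation}
\label{eq:convex}
\nabla\xi\geq0\quad\text{a.e. in }\R^3,\qquad
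\nabla\xi(x)\geq\frac c{L(|x|+1/N)}\quad\text{for a.e. }|x|\leq1 .
\end{equation}
In particular $(\xi(x)-\xi(y))\cdot(x-y)\geq0$ for all $x,y$.

For a configuration $Z$ and $y\in\R^3$ we set
\begin{equation*}
\zeta_i(y)=e^{-|x_i-y|/R},\qquad m_Z(y)=\sum_i\zeta_i(y),\qquad
\kappa_{ij}=\int\frac{\zeta_i(y)\zeta_j(y)}{1+m_Z(y)}\,\frac{dy}{R^3}.
\end{equation*}
Thus $m_Z(y)$ counts the particles near $y$, and $1\leq m_Z(x_i)\leq n$. The virial functional is
\begin{equation}
\label{eq:I}
I(Z)=\sum_{i<j}\kappa_{ij}\,\xi(x_{ij})\cdot v_{ij}.
\end{equation}
The damping it produces is expressed by
\begin{equation*}
\begin{gathered}
w(z,z')=\mathbf 1_{|x-x'|\leq R}\Big(\frac{|v-v'|^2}{L(|x-x'|+1/N)}+\frac{|K(x-x')|}N+1\Big),\\
D(Z)=R\sum_{i\neq j}\frac{w(z_i,z_j)}{m_Z(x_i)} .
\end{gathered}
\end{equation*}

\begin{lemma}
\label{lemma:virial}
If $n(Z)\leq M$, then $|\nabla_{v_i}I|\leq C$, $|I|\leq Ch$ and, almost everywhere,
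\begin{equation}
\label{eq:virial}
R\,\cT I\geq cD-Ch .
\end{equation}
Moreover, if $h(Z,z)\leq M$, then
\begin{equation}
\label{eq:addone}
R\,|I(Z,z)-I(Z)|\leq C .
\end{equation}
\end{lemma}

\begin{proof}
We write $m=m_Z$. Since $\sum_j\zeta_j=m$, we have
\begin{equation}
\label{eq:kappa}
\sum_j\kappa_{ij}\leq\int\zeta_i\,\frac{dy}{R^3}=8\pi,\qquad
\sum_j|\kappa_{ij}-\kappa_{lj}|\leq\int|\zeta_i-\zeta_l|\,\frac{dy}{R^3}\leq C\frac{|x_{il}|}R .
\end{equation}
Restricting the integral to $|y-x_i|\leq R$, where $m(y)\leq e\,m(x_i)$, we also find
\begin{equation}
\label{eq:kappalow}
\kappa_{ij}\geq\frac c{m(x_i)}\geq\frac cM\qquad\text{if }|x_{ij}|\leq R .
\end{equation}
We have $I=\sum_iI_i\cdot v_i$ with $I_i=\sum_{j\neq i}\kappa_{ij}\xi(x_{ij})$. By \eqref{eq:kappa} $|I_i|\leq16\pi$, which proves the first two assertions. It also shows that the field $E_\eps$ contributes $\mathcal O(n)$ to $\cT I$.

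Consider next the free transport, whose action we denote by a dot. It gives
\begin{equation}
\label{eq:free}
\sum_{i<j}\kappa_{ij}\,v_{ij}\cdot\nabla\xi(x_{ij})v_{ij}+\sum_{i<j}\dot\kappa_{ij}\,\xi(x_{ij})\cdot v_{ij}.
\end{equation}
Let $p=\sum_i\zeta_i|v_i|$. Then $R|\dot\zeta_i|\leq\zeta_i|v_i|$, $R|\dot m|\leq p$ and $p^2\leq m\sum_i\zeta_i|v_i|^2$. Hence
\begin{equation*}
\begin{split}
R\sum_{i,j}|\dot\kappa_{ij}|\,(|v_i|+|v_j|)
&\leq\int\Big(\sum_{i,j}\frac{\zeta_i\zeta_j}{1+m}(|v_i|+|v_j|)^2+\frac{2mp^2}{(1+m)^2}\Big)\frac{dy}{R^3}\\
&\leq6\int\sum_i\zeta_i|v_i|^2\,\frac{dy}{R^3}\leq Ch .
\end{split}
\end{equation*}
So the second sum in \eqref{eq:free} is at least $-Ch/R$, while the first is bounded from below by means of \eqref{eq:convex}.

Finally, the internal forces contribute $\frac1N\sum_{i<l}K(x_{il})\cdot(I_i-I_l)$, and
\begin{equation*}
I_i-I_l=2\kappa_{il}\xi(x_{il})+\sum_{j\neq i,l}\kappa_{ij}\big(\xi(x_{ij})-\xi(x_{lj})\big)
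+\sum_{j\neq i,l}(\kappa_{ij}-\kappa_{lj})\xi(x_{lj}).
\end{equation*}
The force $K(x_{il})$ is a nonnegative multiple of $x_{il}=x_{ij}-x_{lj}$. As $\xi$ is monotone, its scalar product with the first sum is nonnegative. Therefore, by \eqref{eq:kappa},
\begin{equation*}
K(x_{il})\cdot(I_i-I_l)\geq|K(x_{il})|\Big(2\kappa_{il}-C\frac{|x_{il}|}R\Big)
\geq\kappa_{il}|K(x_{il})|-\frac{CM}{R^2}.
\end{equation*}
For the last inequality we used \eqref{eq:kappalow} when $|x_{il}|\leq c'R/M$, with $c'$ small, and $|K(x)||x|\leq1/|x|$ otherwise. The errors add up to at most $CnM^2/(NR^2)\leq Cn$.

Since also $\sum_{i<j}\kappa_{ij}\leq Cn$, we conclude that
\begin{equation*}
\cT I\geq c\sum_{i\neq j}\kappa_{ij}w(z_i,z_j)-\frac CRh,
\end{equation*}
and \eqref{eq:virial} follows from \eqref{eq:kappalow}.

In \eqref{eq:addone} all the velocities are bounded by $\sqrt M$. By \eqref{eq:kappa} the pairs containing $z$ contribute at most $C\sqrt M$ to $I(Z,z)$. The addition of $z$ changes the other coefficients $\kappa_{ij}$ by a total amount not exceeding
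\begin{equation*}
\int\sum_{i,j}\frac{\zeta_i\zeta_j\,e^{-|x-y|/R}}{(1+m)^2}\,\frac{dy}{R^3}\leq8\pi .
\end{equation*}
Hence $|I(Z,z)-I(Z)|\leq C\sqrt M=C/R$.
\end{proof}

We can now define the weight. With a constant $\theta\in(0,1]$ to be fixed in the next lemma, we set
\begin{equation*}
\begin{gathered}
W(t,z)=C_0\exp\Big(3-\frac{t-t_0}{\Delta T}+\omega(x)+\beta(t)|v|^2\Big),\\
\Omega(t,Z)=e^{-\theta RI(Z)}\prod_iW(t,z_i).
\end{gathered}
\end{equation*}
We have $W\geq W_0e^{2\delta(1+|v|^2)}$ and $R|I|\leq\delta h$. Thus, for $n\leq M$,
\begin{equation}
\label{eq:Omega}
\Omega\geq e^{\delta h}\prod_iW_0(z_i),\qquad|\nabla_{v_i}\log\Omega|\leq C\jap{v_i}.
\end{equation}
The quantities to be controlled are
\begin{equation*}
\cE=\int g^2\Omega\,dZ,\qquad\cN=\int n\,g^2\Omega\,dZ,\qquad
\cD=\int\big(\nu|\nabla_Vg|^2+(D+h)g^2\big)\Omega\,dZ .
\end{equation*}
Note that $\cE(t_0)=1$ and $\cN\leq\cD$. We write $\bar g=\chi_Mg$.

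\begin{lemma}
\label{lemma:diag}
If $\theta$ is a sufficiently small constant, there is $c_1>0$ such that
\begin{equation*}
\frac{d\cE}{dt}+c_1\cD\leq\Big(C-\frac1{\Delta T}\Big)\cN+2\int\Omega\,\bar g\,\cB\bar g\,dZ .
\end{equation*}
\end{lemma}

\begin{proof}
We multiply \eqref{eq:trunc} by $2\Omega g$ and integrate. The vector field $\cT$ is divergence free, and
\begin{equation*}
-2\nabla_V(\Omega g)\cdot\nabla_Vg\leq-\Omega|\nabla_Vg|^2+\Omega|\nabla_V\log\Omega|^2g^2 .
\end{equation*}
Therefore
\begin{equation*}
\frac{d\cE}{dt}+\nu\int|\nabla_Vg|^2\Omega\,dZ\leq\int\Sigma\,g^2\Omega\,dZ+2\int\Omega\,\bar g\,\cB\bar g\,dZ,
\end{equation*}
where
\begin{equation*}
\Sigma=(\partial_t+\cT)\log\Omega+\frac2N\sum_{i<j}J(z_i,z_j)+\nu|\nabla_V\log\Omega|^2 .
\end{equation*}
Since $\dot\beta u\leq0$, and since $\nabla\omega$ and $E_\eps$ are bounded,
\begin{equation*}
\begin{split}
\Sigma\leq{}&-\frac n{\Delta T}+\sum_i\Big(C|v_i|-\frac\delta T|v_i|^2\Big)+C\nu h-\theta R\,\cT I\\
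&+\frac{2\beta}N\sum_{i<j}(K+\nabla u)(x_{ij})\cdot v_{ij}.
\end{split}
\end{equation*}
The first sum is at most $Cn-\delta h/(2T)$. By \eqref{eq:virial} we can fix $\theta$ so that $-\theta R\,\cT I\leq-c\theta D+\delta h/(4T)$.

In the last sum the singular part of the force has cancelled: by \eqref{eq:u} only the pairs with $r=|x_{ij}|\geq\ell/2$ are present, and each contributes at most $C|v_{ij}|/(Nr^2)$. If $\ell/2\leq r\leq R$, the first two terms of $w$ give $w(z_i,z_j)\geq|v_{ij}|(LNr^3)^{-1/2}$, whence
\begin{equation*}
\frac{|v_{ij}|}{Nr^2}\leq\Big(\frac{2L}{N\ell}\Big)^{1/2}w(z_i,z_j).
\end{equation*}
If $r>R$ we simply use $r^{-2}\leq R^{-2}$. The last sum is thus bounded by
\begin{equation*}
C\Big(\frac L{N\ell}\Big)^{1/2}\frac MR\,D+\frac{CM}{NR^2}\,h .
\end{equation*}
Both coefficients tend to zero, as does $\nu$. Hence $\Sigma\leq(C-1/\Delta T)n-c_1(D+h)$ for some $c_1\in(0,1]$.
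\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}
\label{sub:coupling}

In view of Lemma \ref{lemma:diag} it remains to estimate the three integrals
\begin{equation*}
\mathcal J_l=\Big|\int\Omega\,\bar g\,\cB_l\bar g\,dZ\Big|,\qquad l=1,2,3 .
\end{equation*}
We set
\begin{equation*}
\Psi=\Omega^{1/2}|\bar g|,\qquad\mu(z)=e^{-\omega(x)/2-\delta|v|^2/4}.
\end{equation*}
Note that $\mu\leq1$ and $\mu\in L^2$. Only configurations with $h\leq M$ occur in $\mathcal J_l$. For these, \eqref{eq:addone} gives
\begin{equation}
\label{eq:ratio}
c\,\Omega(Y)W(z)\leq\Omega(Y,z)\leq C\,\Omega(Y)W(z).
\end{equation}
Moreover, by \eqref{eq:fbounds} and because $2\delta\leq\beta\leq b+3\delta$,
\begin{equation}
\label{eq:mu}
\jap v\Big(W^{1/2}\sum_{|\gamma|\leq2}|\partial^\gamma f|+W^{-1/2}\Big)\leq C\mu .
\end{equation}
Consequently, when $\mathcal J_l$ is expressed in terms of $\Psi$, every variable which $\cB$ adds or integrates out carries a factor $C\mu$, with one power of its velocity absorbed.

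\begin{lemma}
\label{lemma:int}
Uniformly in $z$ we have
\begin{equation*}
\begin{gathered}
\int_{|x-x'|\leq R}\frac{k(x-x')^2}{w(z,z')}\,\mu(z')^2\,dz'\leq CL^2,\\
\int_{|x-x'|>R}k(x-x')^2\mu(z')^2\,dz'\leq\frac CR,\qquad\int k(x-x')\mu(z')\,dz'\leq C .
\end{gathered}
\end{equation*}
In particular the kernel $k(x-x')\mu(z)\mu(z')$ defines an operator of norm at most $C$ on $L^2(\R^6)$.
\end{lemma}

\beg{proof}
Let $r=|x-x'|$. For $1/N\leq r\leq R$ we have $k^2/w\leq CL\,r^{-3}|v-v'|^{-2}$. Since $|v|^{-2}$ is locally integrable in $\R^3$, this region contributes at most $CL^2$. For $r<1/N$ we use the last two terms of $w$ to get $k^2/w\leq2N|K|+2u^2\leq CNr^{-2}$, and the integral of this over the ball of radius $1/N$ is bounded.

The second estimate follows from $k\leq Cr^{-2}$. So does the third, using Cauchy-Schwarz in $x'$ for $r>1$. The last assertion is Schur's test.
\end{proof}

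The next lemma deals with the creation and annihilation of pairs. It is here that the normalization in \eqref{eq:I} is exploited.

\begin{lemma}
\label{lemma:pair}
We have
\begin{equation*}
\mathcal J_1\leq C\,\cD^{1/2}\big(L^5\cE+\cN\big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:mecke}, \eqref{eq:coeff}, \eqref{eq:ratio} and \eqref{eq:mu}, the contribution of each of the two terms of $\cB_1$ is bounded by a constant times
\begin{equation*}
\iiint k(x-x')\mu(z)\mu(z')\,\Psi(Y,z,z')\Psi(Y)\,dz\,dz'\,dY=\mathcal J'+\mathcal J'',
\end{equation*}
where $\mathcal J'$ corresponds to $|x-x'|\leq R$ and $\mathcal J''$ to $|x-x'|>R$.

For $\mathcal J'$ we observe that $m_{(Y,z,z')}(x)\leq2+m_Y(x)$. Hence, by definition of $D$,
\begin{equation*}
\iiint\frac{R\,w(z,z')}{2+m_Y(x)}\,\Psi(Y,z,z')^2\,dz\,dz'\,dY\leq\int D\,\Psi^2\,dZ\leq\cD .
\end{equation*}
On the other hand, for fixed $Y$, Lemma \ref{lemma:int} and the identity $\int m_Y\,dx=8\pi R^3n(Y)$ yield
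\begin{equation*}
\begin{split}
\iint_{|x-x'|\leq R}\frac{2+m_Y(x)}{R\,w(z,z')}\,&k(x-x')^2\mu(z)^2\mu(z')^2\,dz\,dz'\\
&\leq\frac{CL^2}R\big(1+R^3n(Y)\big)\leq C\big(L^5+n(Y)\big).
\end{split}
\end{equation*}
By Cauchy-Schwarz, $\mathcal J'\leq C\cD^{1/2}(L^5\cE+\cN)^{1/2}$.

For $\mathcal J''$ we use the standard estimate for pair creation operators. Let
\begin{equation*}
Q(z,z')=\mathbf 1_{|x-x'|>R}\,k(x-x')\mu(z)\mu(z').
\end{equation*}
By Lemma \ref{lemma:int}, $\iint Q^2\leq C/R$ and $Q$ has operator norm at most $C$. By \eqref{eq:mecke},
\begin{equation*}
\mathcal J''=\iint\Psi(Z,z)\sum_jQ(z,z_j)\Psi(Z^j)\,dz\,dZ,\qquad
\iint\Psi(Z,z)^2\,dz\,dZ\leq\cN .
\end{equation*}
Separating the diagonal terms in the square and using \eqref{eq:mecke} again,
\begin{equation*}
\begin{split}
\iint\Big(\sum_jQ(z,z_j)\Psi(Z^j)\Big)^2dz\,dZ
&=\iint Q^2\,dz\,dz'\int\Psi^2\,dY\\
&\quad+\iint\Big(\int Q(z,z')\Psi(Y,z')\,dz'\Big)^2dz\,dY\\
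&\leq\frac CR\,\cE+C\cN .
\end{split}
\end{equation*}
Thus $\mathcal J''\leq C\cN^{1/2}(L^3\cE+\cN)^{1/2}$, and we conclude since $\cN\leq\cD$.
\end{proof}

The operator $\cB_2$ contains velocity derivatives of $g$. They are compensated by the noise, as in \cite{NN}.

\begin{lemma}
\label{lemma:cubic}
We have
\begin{equation*}
\mathcal J_2\leq C\Big(\frac{L^{11}}{\nu N}\Big)^{1/2}\cD .
\end{equation*}
\end{lemma}

\begin{proof}
Define
\begin{equation*}
\Phi(Y;z)=\Omega(Y,z)^{1/2}\big(|\nabla_v\bar g(Y,z)|+\jap v|\bar g(Y,z)|\big).
\end{equation*}
Since $|\nabla_V\chi_M|^2\leq Ch$ and $\nu\leq1$, we have by \eqref{eq:mecke}
\begin{equation}
\label{eq:Phi}
\iint\Phi(Y;z)^2\,dz\,dY\leq C\int\big(|\nabla_Vg|^2+hg^2\big)\Omega\,dZ\leq\frac C\nu\,\cD .
\end{equation}
The two terms of $\cB_2$ contribute
\begin{equation*}
\frac1{\sqrt N}\iiint(\Omega\bar g)(Y,z,z')\,\Gamma\big[\bar g(Y,z)f(z')\big]\,dz\,dz'\,dY
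\end{equation*}
and
\begin{equation*}
\frac1{\sqrt N}\iiint(\Omega\bar g)(Y,z)\,\Gamma\bar g(Y,z,z')\,dz\,dz'\,dY .
\end{equation*}
In the second one we integrate by parts in $v$ and $v'$, and we use $|\nabla_v(\Omega\bar g)(Y,z)|\leq C\Omega(Y,z)^{1/2}\Phi(Y;z)$, which follows from \eqref{eq:Omega}. Then \eqref{eq:coeff}, \eqref{eq:ratio} and \eqref{eq:mu} give in both cases the bound
\begin{equation*}
\frac C{\sqrt N}\iiint k(x-x')\mu(z')\,\Psi(Y,z,z')\,\Phi(Y;z)\,dz\,dz'\,dY .
\end{equation*}
As $m_Z\leq n\leq M$, we have
\begin{equation*}
\iiint w(z,z')\Psi(Y,z,z')^2\,dz\,dz'\,dY\leq\frac MR\,\cD,\qquad
\iiint\Psi(Y,z,z')^2\,dz\,dz'\,dY\leq M\cD .
\end{equation*}
We apply Cauchy-Schwarz, with the first of these bounds for $|x-x'|\leq R$ and with the second for $|x-x'|>R$. By Lemma \ref{lemma:int} and \eqref{eq:Phi},
\begin{equation*}
\mathcal J_2\leq\frac C{\sqrt N}\Big(\frac{ML^2}R\Big)^{1/2}\cD^{1/2}\Big(\frac\cD\nu\Big)^{1/2},
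\end{equation*}
and $ML^2/R=L^{11}$.
\end{proof}

\begin{lemma}
\label{lemma:reg}
We have $\mathcal J_3\leq C(\cE+\cN)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:coeff}, \eqref{eq:ratio} and \eqref{eq:mu} once more. By Lemma \ref{lemma:int} the term containing $B$ is at most
\begin{equation*}
C\iiint k(x-x')\mu(z)\mu(z')\Psi(Y,z)\Psi(Y,z')\,dz\,dz'\,dY\leq C\cN .
\end{equation*}
Since $\sqrt N\ell^2\leq1$, the second and third terms are at most
\begin{equation*}
C\iint\mu(z)\Psi(Y,z)\Psi(Y)\,dz\,dY\leq C\cN^{1/2}\cE^{1/2}.
\end{equation*}
The last one is bounded by $C\ell^2(M+N)\cE\leq C\cE$.
\end{proof}

\noindent\textbf{End of the proof of Proposition \ref{prop:energy}.}
By \eqref{eq:nu} the coefficient of $\cD$ in Lemma \ref{lemma:cubic} is at most $CL^{-1/2}$. Inserting Lemmas \ref{lemma:pair}, \ref{lemma:cubic} and \ref{lemma:reg} in Lemma \ref{lemma:diag} and using Young's inequality, we obtain
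\begin{equation*}
\frac{d\cE}{dt}+\frac{c_1}2\cD\leq CL^5\cE+\Big(C_2-\frac1{\Delta T}\Big)\cN .
\end{equation*}
We choose $\Delta T\leq1/C_2$. Since $\cE(t_0)=1$, Gronwall's lemma gives
\begin{equation*}
\sup_{t_0\leq t\leq t_1}\cE(t)+\int_{t_0}^{t_1}\cD\,dt\leq e^{C_1L^5},
\end{equation*}
and the proposition follows from \eqref{eq:Omega}.\qed

\subsection{End of the proof of Theorem \ref{thm:main}}

We still have to prove Proposition \ref{prop:step}. Let $g$ solve \eqref{eq:trunc} and let $F(t)=e^{-\beta(t)U}\cS_tg(t)$. Then $F(t_0)=G_{t_0}$, and by \eqref{eq:conj} and \eqref{eq:inter}
\begin{equation*}
(\partial_t-\cL)F=e^{-\beta U}\cS_tq,\qquad
q=-(1-\chi_M)\cB g-\chi_M\cB\big((1-\chi_M)g\big).
\end{equation*}
The function $1-\chi_M$ is supported in $h\geq M/2$, and for any function with this support we have $\|\cdot\|_0\leq e^{-\delta M/8}\|\cdot\|_{\delta/2}$. We apply \eqref{eq:crude} with $\sigma=\delta/2$ to the first term of $q$ and with $\sigma=0$ to the second. Since $1+h\leq Ce^{\delta h/4}$, we find
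\begin{equation*}
\|q\|_0\leq CN^7e^{-\delta M/8}\big(\|\nabla_Vg\|_\delta+\|g\|_\delta\big).
\end{equation*}
Recalling that $\nu\geq1/N$ and $M=L^6$, we deduce from Proposition \ref{prop:energy} that
\begin{equation}
\label{eq:res}
\int_{t_0}^{t_1}\|q\|_0\,dt\leq CN^8e^{C_1L^5-\delta M/8}\leq e^{-\delta M/10}.
\end{equation}

Each component of $F$ is an integrable solution of a Kolmogorov equation with smooth Lipschitz drift and integrable source, so it is given by Duhamel's formula. Since $P_t$ is a contraction in $L^1$, $U\geq0$ and $1/f\leq W_0$, estimates \eqref{eq:iso} and \eqref{eq:res} imply
\begin{equation}
\label{eq:end1}
\int\big|P_{t-t_0}G_{t_0}-F(t)\big|\,dZ\leq e^{-\delta M/10}.
\end{equation}
Moreover $(F(t)-e^aG_t)_+\leq(\cS_tg-e^a\Pi_t)_+\leq e^{-a}(\cS_tg)^2/\Pi_t$. Hence, by \eqref{eq:iso} and Proposition \ref{prop:energy},
\begin{equation}
\label{eq:end2}
\int\big(F(t)-e^aG_t\big)_+\,dZ\leq e^{-a}\|g(t)\|_0^2\leq e^{C_1L^5-a}.
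\end{equation}
Adding \eqref{eq:end1} and \eqref{eq:end2} we obtain Proposition \ref{prop:step}, and with it Theorem \ref{thm:main}.\qed

\section{Propagation of chaos}
\label{sec:chaos}

We now draw from Theorem \ref{thm:main} the convergence of the marginals and of the empirical measure. Let $F_{N,k}$ be the marginal of $F_N$ in $k$ of its variables.

\begin{thm}
\label{thm:chaos}
Let $f_0$ satisfy \eqref{eq:data} and let $T>0$. There exist $C$ and $N_0$ such that for all $N\geq N_0$, all $\nu$ in the range \eqref{eq:nu}, all $t\in[0,T]$ and all $1\leq k\leq N$
\begin{equation}
\label{eq:chaos}
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1}\leq C\sqrt{\frac{k(\log N)^5}N}.
\end{equation}
Moreover, for every measurable function $\varphi$ with $|\varphi|\leq1$, the solution of \eqref{eq:system} satisfies
\begin{equation}
\label{eq:emp}
\mathbb P\left(\Big|\frac1N\sum_{i=1}^N\varphi\big(X_i(t),V_i(t)\big)-\int\varphi f(t)\,dz\Big|
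>C\sqrt{\frac{(\log N)^5}N}\right)\leq\frac C{\sqrt N}.
\end{equation}
\end{thm}

\begin{proof}
We omit the time. By Theorem \ref{thm:main} there is $a$ with $L^5\leq a\leq CL^5$ such that
\begin{equation*}
\eta=\int\big(F_N-e^af^{\otimes N}\big)_+\leq\frac C{\sqrt N}\leq\frac12 .
\end{equation*}
The function $F'=(1-\eta)^{-1}\min(F_N,e^af^{\otimes N})$ is a symmetric probability density, with $\|F'-F_N\|_{L^1}\leq2\eta$ and $F'\leq2e^af^{\otimes N}$.

The entropy relative to a product measure is superadditive, and $\{1,\ldots,N\}$ contains at least $N/(2k)$ disjoint blocks of $k$ indices. Therefore the $k$-th marginal $F'_k$ satisfies
\begin{equation*}
\int F'_k\log\frac{F'_k}{f^{\otimes k}}\leq\frac{2k}N\int F'\log\frac{F'}{f^{\otimes N}}\leq\frac{2k}N(a+\log2).
\end{equation*}
Pinsker's inequality gives $\|F'_k-f^{\otimes k}\|_{L^1}^2\leq CkL^5/N$, whence \eqref{eq:chaos}.

By Hoeffding's inequality, the set where the deviation in \eqref{eq:emp} exceeds $2\sqrt{a/N}$ has probability at most $2e^{-2a}$ under $f^{\otimes N}$. Under $F_N$ its probability is thus at most $\eta+2e^{-a}$, which proves \eqref{eq:emp}.
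\end{proof}

\section{Concluding remarks}
\label{sec:final}

We begin with the role of the noise. Apart from the crude bound \eqref{eq:res}, the lower bound in \eqref{eq:nu} is needed only to absorb $\mathcal J_2$. That term describes the action of the fluctuating field on the correlations already present. It loses a velocity derivative, and the loss is compensated as soon as the external diffusion dominates the collisional one. We have not tried to optimize the powers of $\log N$, but our argument does not reach $\nu\leq1/N$. In particular the deterministic problem remains open. The upper bound in \eqref{eq:nu} serves to control the source $\sqrt N\nu\Delta_vf$, which arises because we compare the particles directly with the solution of \eqref{eq:VP}.

\medskip

Next, the positivity of $f_0$ is used to pass from the energy weight, which is adapted to the collisions, to the weight $1/f$, which is required in \eqref{eq:iso}. Compactly supported data, such as those of \cite{NN}, are therefore not covered. A large deflection can throw a particle far outside the support of $f$, and such particles would have to be estimated in a different norm.

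\medskip

Lastly, as in \cite{MMP}, the sign of the interaction is essential. It gives both $U\geq0$ and the positivity of the force terms in Lemma \ref{lemma:virial}, so the proof does not apply to gravitating particles.

\begin{thebibliography}{99}

\bibitem{BH} W. Braun and K. Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, \emph{Comm. Math. Phys.} 56 (1977), 101--113.

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.

\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler, A new approach to the mean-field limit of Vlasov-Fokker-Planck equations, \emph{Anal. PDE} 18 (2025), 1037--1064.

\bibitem{CM} S. Caprino and C. Marchioro, On the plasma-charge model, \emph{Kinet. Relat. Models} 3 (2010), 241--254.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.

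\bibitem{Do} R. L. Dobrushin, Vlasov equations, \emph{Funct. Anal. Appl.} 13 (1979), 115--123.

\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov-Poisson equation and fluctuations, arXiv:2608.04104.

\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov-Poisson system, arXiv:2504.01471.

\bibitem{FW} X. Feng and Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov-Poisson-Fokker-Planck equations, arXiv:2609.08640.

\bibitem{HJ} M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 891--940.

\bibitem{JW} P.-E. Jabin and Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, \emph{J. Funct. Anal.} 271 (2016), 3588--3627.

\bibitem{JiW} N. Jiang and J. Wu, Quantitative propagation of chaos in total variation for unregularized Vlasov-Riesz-Fokker-Planck systems, arXiv:2609.23709.

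\bibitem{La} O. E. Lanford, Time evolution of large classical systems, in \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics 38, Springer, 1975, 1--111.

\bibitem{LaP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{LzP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov-Poisson system, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 1201--1231.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, \emph{Invent. Math.} 105 (1991), 415--430.

\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006), 68--79.

\bibitem{MMP} C. Marchioro, E. Miot and M. Pulvirenti, The Cauchy problem for the 3-D Vlasov-Poisson system with point charges, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 1--26.

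\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.

\bibitem{RS} I. Rodnianski and B. Schlein, Quantum fluctuations and rate of convergence towards mean field dynamics, \emph{Comm. Math. Phys.} 291 (2009), 31--61.

\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows (with an appendix by M. Duerinckx and S. Serfaty), \emph{Duke Math. J.} 169 (2020), 2887--2935.

\end{thebibliography}

\end{document}
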